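\documentclass[11pt,twoside]{amsart}
\usepackage[margin=3.1cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thma}{Theorem}[section]
\newtheorem{lemma}[thma]{Lemma}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\es}{es}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We study the Abelian sandpile on $\Z^d$, $d\ge2$, for any finite-range toppling rule which conserves sand and has a nonzero drift. A gauge transformation turns the drift into a mass, and the stationary measure is shown to have exponentially decaying correlations. The avalanches nevertheless remain critical. We find the tails of their radius, duration, area and size up to constants. The exponents are those of the fully directed model of Dhar and Ramaswamy, with a logarithmic correction in dimension three.
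\end{abstract}

\title{The avalanche exponents of a drifted sandpile model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Most lattice models are critical only when a parameter is tuned to a special value. The sandpile of Bak, Tang and Wiesenfeld \cite{BTW} is the standard example of a model which reaches a critical state without tuning. Grains are added one at a time, and a single grain can set off an {\it avalanche} of any size. The basic problem is to find the exponents of these avalanches.

One would also like to know which changes of the dynamics alter the exponents. If sand is lost at every toppling, the avalanches become small. If sand is conserved but prefers some direction, they stay large. Dhar and Ramaswamy \cite{DR} solved an extreme case, in which grains only move forwards. It is expected that any bias, however weak, puts the sandpile in the same universality class as their model.

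In this paper, we prove this prediction for the tails of the avalanches, in every dimension $d\ge 2$ and for every translation invariant finite-range rule. The starting point is an idea from Chhita's work on off-critical dimers \cite{Chh}: a spanning tree with drift is a massive model written in a different gauge.

\subsection{Overview of Setup}

A {\it toppling rule} is a finitely supported function $a:\Z^d\to\{0,1,2,\dots\}$ with $a(0)=0$ whose support generates the group $\Z^d$. Put
\begin{equation*}
D=\sum_v a(v),\qquad m=\frac1D\sum_v a(v)\,v .
\end{equation*}
We call the rule {\it drifted} if $m\neq0$. A configuration $\eta$ assigns a number of grains to each site. A site $x$ holding at least $D$ grains is {\it unstable}. It {\it topples} by sending $a(v)$ grains to $x+v$ for each $v$.

On a finite set $\Lambda\subset\Z^d$, the grains sent out of $\Lambda$ are lost. Consider the Markov chain which adds a grain at a uniform site and then topples until every site is stable. Its stationary measure $\nu_\Lambda$ is uniform on the set $\cR_\Lambda$ of {\it recurrent} configurations \cite{Dha}.

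Add a grain at the origin $o$ to a stable configuration, on $\Lambda$ or on $\Z^d$. At each time step, let every unstable site topple once. The {\it size} $S$ of the avalanche is the number of topplings, and its {\it area} $A$ is the number of sites which topple. Its {\it radius} $R$ is the largest distance from $o$ to such a site, and its {\it duration} $T$ is the number of steps. All four are zero if nothing topples.

\subsection{Results}

Throughout, $d\ge2$ and the rule is drifted. The constants $c,C>0$, and those implied by $\asymp$, depend only on the rule. Our first result says that the stationary state is massive.

\begin{thma}\label{thm:measure}
As $\Lambda$ increases to $\Z^d$, the measures $\nu_\Lambda$ converge weakly to a measure $\nu$, which does not depend on the exhaustion and is a translation equivariant factor of an i.i.d.\ field. If $f_1$ and $f_2$ are bounded by one and depend on the finite sets $B_1$ and $B_2$ respectively, then
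\begin{equation*}
|\Cov_\nu(f_1,f_2)|\le C\,(|B_1|+|B_2|)\,e^{-c\dist(B_1,B_2)}.
\end{equation*}
\end{thma}

The avalanches in this state are nevertheless critical. The following is our main result.

\begin{thma}\label{thm:exponents}
For all $r\geq3$ and $n\ge3$,
\begin{equation*}
\nu(R\ge r)\asymp\nu(T\ge r)\asymp
\begin{cases} r^{-1/2} & d=2,\\ r^{-1}\log r & d=3,\\ r^{-1} & d\ge4,\end{cases}
\end{equation*}
and
\begin{equation*}
\nu(A\ge n)\asymp\nu(S\ge n)\asymp
\begin{cases} n^{-1/3} & d=2,\\ n^{-1/2}(\log n)^{1/2} & d=3,\\ n^{-1/2} & d\ge4.\end{cases}
\end{equation*}
The upper bounds also hold for $\nu_\Lambda$, uniformly over finite sets $\Lambda\ni o$.
\end{thma}

For example, let a toppling on the square grid send $101$ grains east and $100$ grains in each of the other three directions. The size then has tail $n^{-1/3}$, as it does when grains only move east and north.

The proofs compare avalanches with a spanning forest generated by a drifted random walk. The gauge transformation shows that this walk rarely closes a large loop, which makes the stationary state local. The exponents come from the capacity of a path running along the drift. We do not obtain asymptotic constants, and our bounds are not uniform as $m\to0$. In particular, they say nothing about the symmetric sandpile.

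\subsection{Related Results and Motivating Remarks}

In the model of \cite{DR}, the stationary measure is a product measure and each site topples at most once. An avalanche is then a cluster of the voter model in dimension $d-1$, whose survival probability was found by Bramson and Griffeath \cite{BG}. Other fully directed planar rules are treated in \cite{DPECZ}. Once grains can move backwards, the heights are dependent, sites topple repeatedly, and this description is lost. For biased nearest neighbor rules, Tsuchiya and Katori \cite{TK} computed the mean avalanche size. They found that any bias changes its growth from quadratic to linear in the side of the box. The book \cite{Pru} surveys the physics literature on anisotropic sandpiles. We are not aware of an earlier proof of the tail exponents for a drifted rule which allows backward moves.

For the symmetric sandpile, the thermodynamic limit was constructed in \cite{AJ,JR}, and bounds on the exponents were given in \cite{BHJ}. Hutchcroft \cite{Hut} determined the exponents for $d\ge5$, and Hutchcroft and Sousi \cite{HS} studied the logarithmic corrections for $d=4$. For dissipative sandpiles, see \cite{MRS}.

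Chhita \cite{Chh} showed that a drifted dimer model, equivalently a drifted spanning tree, has the same law as a dimer model governed by a massive Laplacian. The two operators differ by an exponential conjugation, which cancels around every cycle. This idea was developed in \cite{BH,Rey}, and the near-critical height function has since been identified with a sine-Gordon field \cite{BMR}. These papers do not consider sandpiles.

We borrow several other tools. The burning bijection is due to Majumdar and Dhar \cite{MD}, and burning in phases was used by Gamlin and J\'arai \cite{GJ}. Waves were introduced in \cite{IKP}, and last waves were studied in \cite{DM}. The recursion in Lemma \ref{lem:upper} is a non-reversible version of the one in \cite{Hut}, from which we also take the passage from waves to avalanche sizes. The three dimensional case of Lemma \ref{app:cap} follows Lawler's method for the simple random walk in four dimensions \cite{Law}. We add three things. Burning in the order of the drift makes the bijection local. A deterministic capacity bound gives the sharp order in every dimension, including those at and below the critical one. Finally, running all the waves at the same time controls the duration.

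\subsection{Overview of the Paper}

Section \ref{sec:setup} recalls the facts we need about sandpiles and forests, and introduces the gauge transformation. Section \ref{sec:measure} gives the bijections and proves Theorem \ref{thm:measure}. In Section \ref{sec:avalanches}, we estimate the Green's function, prove Theorem \ref{thm:exponents} and interpret both theorems in terms of the amoeba. Two random walk lemmas are proved in the Appendix.

\section{Setup}\label{sec:setup}

\subsection{Some Notation}

Let $L=\max\{|v|:a(v)>0\}$. The {\it level} of a site is $\ell(x)=x\cdot m/|m|$. Regard $\Z^d$ as a directed graph with $a(v)$ parallel edges from $x$ to $x+v$. Every site has $D$ outgoing and $D$ incoming edges.

The {\it forward walk} $X$ follows a uniform outgoing edge at each step, and the {\it backward walk} $Y$ follows a uniform incoming edge in reverse. Both start at $o$ unless stated otherwise, so $Y$ has the law of $-X$. Put $G(x)=\sum_{n\ge0}\P(X_n=x)$. The backward walk from $y$ visits $z$ an expected $G(y-z)$ times. We write $\LE$ for chronological loop erasure, $|\gamma|$ for the number of steps of a path $\gamma$, and $\Lambda_o=\Lambda\setminus\{o\}$. For $r\ge3$, let
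\begin{equation*}
b(r)=\begin{cases} r^{1/2}& d=2,\\ r/\log r& d=3,\\ r& d\ge4.\end{cases}
\end{equation*}
This function is increasing, and $b(3r)\le3b(r)$.

\subsection{Recurrent Configurations and Forests}

The toppling matrix is $\Delta_\Lambda(x,y)=D\one_{x=y}-a(y-x)$ for $x,y\in\Lambda$. The matrix $D\Delta_\Lambda^{-1}$ is the Green's function of $X$ killed on leaving $\Lambda$. Hence $0\le\Delta^{-1}_\Lambda(y,x)\le G(x-y)/D$.

The result of stabilizing, and the number of topplings at each site, do not depend on the order of the topplings. We use two further facts, which can be found in \cite[Sections 2 and 4]{HLMPPW}. The second holds because in-degrees equal out-degrees.

\begin{itemize}
\item[(R1)] Adding a grain at a given site and stabilizing permutes $\cR_\Lambda$. Each class of $\Z^\Lambda$ modulo the rows of $\Delta_\Lambda$ contains exactly one recurrent configuration, so $|\cR_\Lambda|=\det\Delta_\Lambda$.
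\item[(R2)] A stable $\eta$ is recurrent if and only if every nonempty $B\subset\Lambda$ contains a site $x$ such that $\eta(x)$ is at least the number of edges from $B$ to $x$.
\end{itemize}

Let $u(x)$ be the number of topplings at $x$ in the avalanche, and let $\eta'$ be the final configuration. Then
\begin{equation}\label{eq:odometer}
u(x)=\sum_{y\in\Lambda}(\eta+\delta_o-\eta')(y)\,\Delta_\Lambda^{-1}(y,x).
\end{equation}
Under $\nu_\Lambda$, the configurations $\eta$ and $\eta'$ have the same law by (R1). This gives Dhar's formula
\begin{equation}\label{eq:dhar}
\E_{\nu_\Lambda}u(x)=\Delta_\Lambda^{-1}(o,x)\le G(x)/D .
\end{equation}

A {\it forest} on $\Lambda$ is a choice of one incoming edge at each site of $\Lambda$, such that the chosen edges contain no cycle. The other end of the edge chosen at $x$ is the {\it parent} of $x$. Following parents gives the {\it path} of $x$, which ends at a site outside $\Lambda$, called a {\it root}. The {\it descendants} of $y$ are the sites whose path contains $y$, including $y$ itself. By the matrix-tree theorem, there are $\det\Delta_\Lambda$ forests.

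We use Wilson's algorithm \cite{Wil} in the following form. Give each site of $\Z^d$ an infinite stack of independent uniform incoming edges. Popping cycles in $\Lambda$ produces a uniform forest $F_\Lambda$, which depends only on the stacks in $\Lambda$. For each $y\in\Lambda$, the path of $y$ in $F_\Lambda$ is the loop erasure of the backward walk from $y$ which reads the stacks, stopped on leaving $\Lambda$. Given this path $\gamma$, the remaining edges form a uniform forest on $\Lambda\setminus\gamma$.

For $\Lambda\ni o$, we write $\cP$ for the set of descendants of $o$ in $F_\Lambda$. We write $\cW$ for the set of descendants of the root $o$ in $F_{\Lambda_o}$. By Wilson's algorithm,
\begin{equation}\label{eq:onepoint}
\P(x\in\cW)\le G(x).
\end{equation}

\subsection{Gauge Transformation}

Conjugating $\Delta_\Lambda$ by the diagonal matrix with entries $e^{\mu\cdot x}$ replaces the weights $a(v)$ by $a(v)e^{-\mu\cdot v}$. The diagonal entry $D$ and the weight of every closed loop are unchanged. For a nearest neighbor rule with positive weights, a suitable $\mu$ makes the weights symmetric. One obtains a massive Laplacian with killing rate
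\begin{equation*}
\sum_{i=1}^d\Big(\sqrt{a(e_i)}-\sqrt{a(-e_i)}\Big)^2,
\end{equation*}
which is the passage between the drifted and massive operators in \cite{Chh}. A general rule cannot be made symmetric, but it can still be made massive.

\begin{lemma}\label{lem:gauge}
There are $\theta>0$ and $\kappa<1$ such that, for all $n\ge0$, $k\in\R$ and $x\in\Z^d$,
\begin{equation}\label{eq:gauge}
\P(\ell(X_n)\le k)\le e^{\theta k}\kappa^n,\qquad G(x)\le Ce^{\theta\ell(x)-c|x|}.
\end{equation}
Moreover, for $k\in\R$ and $r\ge0$,
\begin{equation}\label{eq:slabs}
\sum_{\ell(x)\le -r}G(x)\le Ce^{-\theta r},\quad\ \sum_{k\le\ell(x)\le k+L}G(x)\le C,\quad\ \sum_{\ell(x)\le r}G(x)\le C(1+r).
\end{equation}
\end{lemma}

\begin{proof}
The function $\kappa(\theta)=D^{-1}\sum_va(v)e^{-\theta\ell(v)}$ satisfies $\kappa(0)=1$ and $\kappa'(0)=-|m|$. Fix $\theta>0$ with $\kappa=\kappa(\theta)<1$. Then $e^{-\theta\ell(x)}\P(X_n=x)$ is the $n$-step kernel of a walk killed with probability $1-\kappa$ at each step, so its total mass is $\kappa^n$. This gives the first bound in \eqref{eq:gauge}. The second follows because $x$ cannot be reached in fewer than $|x|/L$ steps.

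Summing the first bound over $n$ gives the first estimate in \eqref{eq:slabs}. By the Markov property at the first visit, the expected time spent in a slab of width $L$ is at most $\sum_n\P(\ell(X_n)\le L)\le C$. The last estimate follows from the other two.
\end{proof}

\section{The Stationary Measure}\label{sec:measure}

In this section, we relate recurrent configurations to forests. One ordering of the burning procedure gives Theorem \ref{thm:measure}, and another describes the avalanches.

\subsection{Bijections with Forests}

Fix a function $\rho:\Z^d\to\R$ and let $\eta\in\cR_\Lambda$. We burn the sites of $\Lambda$ together with the roots which have an edge into $\Lambda$. There is one {\it phase} for each value $j$ taken by $\rho$ on these sites, in increasing order. Each phase consists of {\it rounds}.

In round $0$ of phase $j$, burn the roots with $\rho=j$. In round $n\ge1$, simultaneously burn every unburnt $x\in\Lambda$ such that $\rho(x)\le j$ and $\eta(x)$ is at least the number of edges into $x$ from unburnt sites. The phase ends at the first round $n\geq1$ in which nothing burns. By (R2), every site burns eventually. The {\it stamp} of a site is the pair $(j,n)$ at which it burns, and stamps are ordered lexicographically. We also fix a translation invariant ordering of the edges into each site.

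\begin{lemma}\label{lem:burn}
There is a bijection from $\cR_\Lambda$ to the forests on $\Lambda$ with the following properties.
\begin{itemize}
\item[(i)] If the parent of $x$ has stamp $(j,n)$, then $x$ has stamp $(j,n+1)$ when $\rho(x)\le j$, and stamp $(\rho(x),1)$ when $\rho(x)>j$.
\item[(ii)] The height $\eta(x)$ is determined by $\rho(x)$, the edge chosen at $x$, and the stamps of $x$ and of the sites $x-v$ with $a(v)>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in\Lambda$ have stamp $(j,n)$, and let $h(x)$ be the number of edges into $x$ from sites with stamp at least $(j,n)$. If $n=1$ and $\rho(x)=j$, let $\cC(x)$ be the set of all the other edges into $x$. Otherwise, let $\cC(x)$ be the set of edges into $x$ from sites with stamp $(j,n-1)$. We claim that
\begin{equation*}
h(x)\le\eta(x)<h(x)+|\cC(x)|.
\end{equation*}
The first inequality is the burning rule. In the first case, the second inequality says that $\eta(x)<D$. In the other case, it says that $x$ did not burn in the previous round or, if $n=1$, at the end of the previous phase.

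Choose at $x$ the edge in position $\eta(x)-h(x)+1$ of $\cC(x)$. Parents have smaller stamps than their children, so the result is a forest. Properties (i) and (ii) follow from the construction. A root $y$ has stamp $(\rho(y),0)$, so by (i) the forest determines all the stamps. By (ii), it then determines $\eta$. The map is therefore injective, and both sets have $\det\Delta_\Lambda$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Take $\rho=\ell$, and let $\eta_\Lambda$ be the configuration corresponding to $F_\Lambda$. It has law $\nu_\Lambda$. By Lemma \ref{lem:burn}(i), the phase of a site $y$ is the highest level on its path. If this level is not attained at the root, then the round of $y$ is one plus the number of steps from $y$ to the last site attaining it.

Let $Y$ be the backward walk from $y$ which reads the stacks. Let $t_0$ be the last time that $\ell(Y_t)\ge\ell(y)$, and let $t_1\geq t_0$ be the last time that $Y$ visits the set $Y[0,t_0]$. By \eqref{eq:gauge}, $\P(t_0>n)\le C\kappa^n$. If $t_0\le\delta n$ and $t_1>n$, then $\ell(Y_t)\ge\ell(y)-L\delta n$ for some $t>n$. This has probability at most $Ce^{\theta L\delta n}\kappa^n$. Choosing $\delta$ small gives
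\begin{equation}\label{eq:local}
\P(t_1>n)\le Ce^{-cn}.
\end{equation}

Suppose that $\Lambda$ contains the closed ball of radius $Lt_1$ about $y$. Then $Y$ leaves $\Lambda$ after time $t_1$. The loop erasure leaves each of its sites along the edge which $Y$ used at its last visit there. Hence the path of $y$, up to its first site outside $Y[0,t_0]$, is the same for all such $\Lambda$. That site and all later ones are visited after time $t_0$, so their levels are below $\ell(y)$. It follows that the stamp of $y$ and the edge chosen at $y$ are the same for all such $\Lambda$.

Apply this to $x$ and to the sites $x-v$, and use Lemma \ref{lem:burn}(ii) and \eqref{eq:local}. With probability at least $1-Ce^{-cr}$, the height $\eta_\Lambda(x)$ takes the same value for all finite $\Lambda$ containing the ball $B(x,r)$. Thus $\eta_\Lambda$ converges almost surely to a configuration $\eta$ which does not depend on the exhaustion. A translation shifts all phases by a constant, so $\eta$ is an equivariant function of the stacks.

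Finally, take $r=\dist(B_1,B_2)/3$ and replace $\eta(x)$ by $\eta_{B(x,r)}(x)$ for each $x\in B_1\cup B_2$. This changes $(f_1,f_2)$ with probability at most $C(|B_1|+|B_2|)e^{-cr}$. The new variables depend on disjoint sets of stacks, so they are independent.
\end{proof}

\subsection{Waves}

Let $\eta\in\cR_\Lambda$ and add a grain at $o$. If $o$ is unstable, topple it once and then stabilize $\Lambda_o$. This is the first {\it wave}. Repeat as long as $o$ is unstable. Let $N=u(o)$ be the number of waves, and let $W_k$ be the set of sites which topple in the $k$th wave.

No site topples twice in a wave, since the first site to do so would have received more than $D$ grains. In particular, $o$ holds exactly $D$ grains at the start of each wave. The $k$th wave is the last one if and only if some edge into $o$ comes from outside $W_k$.

Let $\xi_k$ be the configuration on $\Lambda_o$ at the start of the $k$th wave. By (R2), $\xi_1\in\cR_{\Lambda_o}$, and so $\xi_k\in\cR_{\Lambda_o}$ for all $k\le N$ by (R1). Apply Lemma \ref{lem:burn} on $\Lambda_o$, with $\rho=1$ on $\Lambda$ and $\rho=2$ elsewhere. Call the resulting forest $F_k$.

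The first phase of this burning is exactly the wave. Indeed, a site is unstable when its height plus the number of edges from toppled sites is at least $D$, which is the burning rule. Hence $W_k$ is the set of descendants of $o$ in $F_k$. If $n_k(x)$ is the length of the path of $x\in W_k$, then $x$ is unstable once the sites of $W_k$ with smaller $n_k$ have toppled.

\begin{lemma}\label{lem:waves}
For every function $\Phi\ge0$ of the forests on $\Lambda_o$,
\begin{equation}\label{eq:waves}
\E_{\nu_\Lambda}\sum_{k=1}^N\Phi(F_k)=\Delta_\Lambda^{-1}(o,o)\,\E\,\Phi(F_{\Lambda_o})\le C\,\E\,\Phi(F_{\Lambda_o}).
\end{equation}
For every $U\subset\Lambda$,
\begin{equation}\label{eq:last}
\nu_\Lambda(N\ge1,\,W_N=U)\le\P(\cP=U)\le D\,\nu_\Lambda(N\ge1,\,W_N=U).
\end{equation}
\end{lemma}

\begin{proof}
We show that $(\eta,k)\mapsto\xi_k$ is a bijection from the pairs with $\eta\in\cR_\Lambda$ and $1\le k\le N$ onto $\cR_{\Lambda_o}$. The configurations $\xi_k+D\delta_o$ and $\eta+\delta_o$ agree modulo the rows of $\Delta_\Lambda$. So $\xi_k$ determines $\eta$ by (R1). It also determines $k$, because a repetition $\xi_j=\xi_k$ would make the avalanche periodic. By \eqref{eq:dhar} and Cramer's rule, the number of pairs is
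\begin{equation*}
|\cR_\Lambda|\,\Delta_\Lambda^{-1}(o,o)=\det\Delta_{\Lambda_o}=|\cR_{\Lambda_o}|.
\end{equation*}
The map is therefore a bijection, and \eqref{eq:waves} follows.

Let $f(U)$ be the number of forests on $\Lambda_o$ in which $o$ has descendant set $U$. Let $j(U)\le D$ be the number of edges into $o$ from outside $U$. By the bijection,
\begin{equation*}
\nu_\Lambda(N\ge1,\,W_N=U)=f(U)\one_{j(U)\ge1}/|\cR_\Lambda|.
\end{equation*}
A forest on $\Lambda$ is a forest on $\Lambda_o$ together with an edge into $o$ which creates no cycle. Hence $\P(\cP=U)=f(U)j(U)/|\cR_\Lambda|$, and \eqref{eq:last} follows.
\end{proof}

\begin{lemma}\label{lem:number}
Uniformly in $\Lambda$, we have $\nu_\Lambda(N\ge k)\le Ce^{-ck}$.
\end{lemma}

\begin{proof}
Suppose that $N\geq1$ and that every site which topples has level at least $-r$, where $r\ge0$. The quantity $(\eta+\delta_o-\eta')(y)$ is at most $D$, and it is at most $0$ if $y$ does not topple. By \eqref{eq:odometer} and \eqref{eq:slabs},
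\begin{equation*}
N\le\sum_{\ell(y)\ge-r}G(-y)\le C(1+r).
\end{equation*}
By \eqref{eq:dhar} and \eqref{eq:slabs}, some site of level below $-r$ topples with probability at most $Ce^{-\theta r}$.
\end{proof}

\section{Avalanches}\label{sec:avalanches}

By Lemma \ref{lem:waves}, upper bounds for $\cW$ apply to all the waves together, and lower bounds for $\cP$ apply to the last wave. Both kinds of bound come from the capacity of a path, which we estimate first.

\subsection{Green's Functions and Capacity}

\begin{lemma}\label{lem:green}
For all $x$, we have $G(x)\le C(1+|x|)^{-(d-1)/2}$. There is $n_0$ such that $G(x)\ge cn^{-(d-1)/2}$ whenever $n\ge n_0$ and $|x-mn|\le2L\sqrt n$.
\end{lemma}

\begin{proof}
Let $p_t$ be the law at time $t$ of the forward walk run in continuous time at rate one. Then $G=\int_0^\infty p_t\,dt$. The Fourier transform of $p_t$ at $\zeta\in[-\pi,\pi]^d$ has modulus
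\begin{equation*}
\exp\Big(-\frac tD\sum_va(v)(1-\cos\zeta\cdot v)\Big)\le e^{-ct|\zeta|^2},
\end{equation*}
because the support of $a$ generates $\Z^d$. Hence $p_t\le C(1+t)^{-d/2}$, and the local central limit theorem applies to $p_t$. Integrating the latter over $n\le t\le n+\sqrt n$ gives the lower bound.

If the walk is at $x$ at time $t$, then its increment over one half of $[0,t]$ differs from $mt/2$ by at least $|x-mt|/2$. Use Markov's inequality with the $2d$th moment on that half, and the uniform bound on the other half. This gives
\begin{equation*}
p_t(x)\le C(1+t)^{-d/2}\Big(1+\frac{|x-mt|}{\sqrt{1+t}}\Big)^{-2d}.
\end{equation*}
Let $x\ne o$. Since $|x-mt|\ge\big||x|-|m|t\big|$, the times with $|x|/2\le|m|t\le2|x|$ contribute at most $C|x|^{-d/2}|x|^{1/2}$ to $G(x)$. At all other times, $|x-mt|\ge c(|x|+t)$, so $p_t(x)\le C(|x|+t)^{-d}$. These times contribute at most $C|x|^{1-d}$. Finally, $G(o)\le C$ by \eqref{eq:gauge}.
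\end{proof}

For a finite set $K$ and $z\in K$, let $\es_K(z)$ be the probability that the backward walk from $z$ never returns to $K$. The {\it capacity} of $K$ is $\Cp(K)=\sum_{z\in K}\es_K(z)$. Decomposing at the last visit to $K$ gives
\begin{equation}\label{eq:lastexit}
\P_y(Y\text{ visits }K)=\sum_{z\in K}G(y-z)\es_K(z)\qquad(y\in\Z^d).
\end{equation}

\begin{lemma}\label{lem:caplower}
Let $r\ge4L$. Every path with steps of length at most $L$ from a site of level at least $r$ to $o$ contains a set $K\not\ni o$ with $\Cp(K)\ge c\,b(r)$.
\end{lemma}

\begin{proof}
Let $n=\lfloor r/2L\rfloor$. For $1\le i\le n$, let $x_i$ be the last site of the path with level at least $2iL$. Its level is less than $(2i+1)L$, so $|x_i-x_j|\ge|i-j|$. Take $K=\{x_1,\dots,x_n\}$ and sum \eqref{eq:lastexit} over $y\in K$. By Lemma \ref{lem:green},
\begin{equation*}
n\le\Cp(K)\max_{z\in K}\sum_{y\in K}G(y-z)\le C\Cp(K)\sum_{k=1}^nk^{-(d-1)/2}.
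\end{equation*}
The last sum is of order $n/b(r)$.
\end{proof}

Lemma \ref{app:cap} in the Appendix shows that this order is attained by the range of the walk.

\subsection{The Upper Bound}

Let $Q(r)$ be the supremum, over all finite $\Lambda\ni o$, of the probability that $\cW$ contains a site of level at least $r$.

\begin{lemma}\label{lem:upper}
For $r\ge3$, we have $Q(r)\le C/b(r)$.
\end{lemma}

\begin{proof}
Fix $\Lambda$ with $\Lambda_o\neq\emptyset$. To each edge entering $\Lambda_o$ from outside, attach an independent Poisson process of rate one on $[0,\infty)$. At each of its points, start an {\it excursion} along that edge, and continue it as a forward walk until it leaves $\Lambda_o$. For $s\ge0$, consider the excursions at times in $[s,\infty)$, in order. Let $F^s$ consist of the edges by which they first enter the sites of $\Lambda_o$.

These excursions form a random walk on the graph obtained by identifying all sites outside $\Lambda_o$. We use the Aldous--Broder theorem for general chains \cite{Ald,Bro,FM}. It says that the first entrance tree of a finite irreducible chain has probability proportional to the product, over its edges directed towards the starting point, of the transition probabilities of the reversed chain. Here in-degrees equal out-degrees, so the reversed chain is the backward walk and every factor is $1/D$. Thus $F^s$ is a uniform forest on $\Lambda_o$. It is independent of the excursions before time $s$, which we call {\it early}.

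We make two observations. First, let $K\subset\Lambda_o$. Reversing the part of an excursion before its first visit to $K$ shows that excursions visit $K$ at rate
\begin{equation*}
D\sum_{z\in K}\P_z(Y\text{ leaves }\Lambda_o\text{ before returning to }K)\ge\Cp(K).
\end{equation*}
So the early excursions miss $K$ with probability at most $e^{-s\Cp(K)}$.

Second, suppose that no early excursion starts at $o$, which fails with probability at most $Ds$. Let $x\in\Lambda_o$ be visited early. Its parent in $F^0$ is either a site of $\Lambda_o$ which is visited early, or a root other than $o$. So $x$ is not a descendant of $o$. Therefore every path of $F^0$ which ends at $o$ avoids the sites of $\Lambda_o$ visited early, and is also a path of $F^s$.

Now let $r\ge4L$, and suppose that $o$ has a descendant of level at least $3r$ in $F^0$. The path of this descendant contains a site $y$ with $r\le\ell(y)<r+L$. Unless an early excursion starts at $o$, the following three things hold:
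\begin{itemize}
\item the path $\gamma$ of $y$ in $F^s$ ends at $o$;
\item $y$ has a descendant of level at least $\ell(y)+r$ in $F^s$;
\item no site of $\gamma\setminus\{o\}$ is visited early.
\end{itemize}
For a fixed $y$, the first has probability at most $G(y)$ by \eqref{eq:onepoint}. Given $\gamma$, the rest of $F^s$ is a uniform forest on $\Lambda\setminus\gamma$. The descendants of $y$ then form a translate of $\cW$ for a different finite set, so the second has conditional probability at most $Q(r)$. Given $F^s$, the third has probability at most $e^{-csb(r)}$, by Lemma \ref{lem:caplower} and the first observation. Summing over $y$ with \eqref{eq:slabs}, and taking the supremum over $\Lambda$, we get
\begin{equation*}
Q(3r)\le Ds+Ce^{-csb(r)}Q(r).
\end{equation*}

Take $s=C_1/b(r)$, with $C_1$ so large that the coefficient of $Q(r)$ is at most $1/6$. Since $b(3r)\le3b(r)$,
\begin{equation*}
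b(3r)Q(3r)\le3DC_1+\tfrac12\,b(r)Q(r).
\end{equation*}
Hence $bQ$ is bounded along the sequence $4L\cdot3^k$. The lemma follows because $Q$ is decreasing.
\end{proof}

\subsection{The Lower Bound}

\begin{lemma}\label{lem:lower}
Let $r\ge4L$, and let $Z$ be the number of sites $x\in\cP$ with $r\le\ell(x)<2r$. Along any exhaustion of $\Z^d$, for all sufficiently large $\Lambda$,
\begin{equation*}
\P\big(Z\ge c\,r\,b(r)\big)\ge c/b(r).
\end{equation*}
\end{lemma}

\begin{proof}
We estimate the first two moments of $Z$. The backward walk is transient, so as $\Lambda$ increases, $\P(x\in\cP)$ tends to $\P(-x\in\LE(Y[0,\infty)))$. The infinite loop erasure has steps of length at most $L$ and its level tends to $-\infty$. It therefore has at least $\lfloor r/L\rfloor$ sites $w$ with $r\le-\ell(w)<2r$. By Fatou's lemma, $\E Z\ge r/4L$ for large $\Lambda$.

For the second moment, run Wilson's algorithm from $x$ and then from $y$. Let $Y^x$ be the walk from $x$. If both sites lie in $\cP$, then $Y^x_t=o$ for some $t$ such that the walk from $y$ visits $K=Y^x[0,t]$. The sites of $K$ have level at least $-Lt$. By \eqref{eq:lastexit} and \eqref{eq:slabs},
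\begin{equation*}
\sum_{\ell(y)<2r}\P_y(Y\text{ visits }K)\le C(r+t)\Cp(K).
\end{equation*}
Summing over $x$ and $t$, and translating the first walk to start at $o$, gives
\begin{equation*}
\E Z^2\le C\sum_{t\ge0}(r+t)\,\E\Big[\one_{-\ell(Y_t)<2r}\Cp(Y[0,t])\Big].
\end{equation*}
Choose $C_2$ so that $e^{2\theta r}\kappa^t\le\kappa^{t/2}$ for $t>C_2r$. By \eqref{eq:gauge} and the bound $\Cp(Y[0,t])\le t+1$, these times contribute $O(1)$. By Lemma \ref{app:cap}, each remaining term is at most $Crb(r)$. Hence $\E Z^2\le Cr^2b(r)$.

By Lemmas \ref{lem:waves} and \ref{lem:upper}, $\P(Z>0)\le C/b(r)$. Put $z=\E Z/(2\P(Z>0))$, so that $z\ge crb(r)$. The values of $Z$ below $z$ contribute at most half of $\E Z$. The Cauchy--Schwarz inequality then gives
\begin{equation*}
\P(Z\ge z)\ge\frac{(\E Z)^2}{4\,\E Z^2}\ge\frac c{b(r)}.\qedhere
\end{equation*}
\end{proof}

\subsection{Duration and the Exponents}

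Adding up the durations of the waves would lose a logarithm when $d\ge3$. Instead, we show that all the waves travel at the same speed, so that they can follow closely behind one another. Let $\alpha$ be the constant of Lemma \ref{app:speed}.

\begin{lemma}\label{lem:duration}
For all large $r$, uniformly in $\Lambda$, we have $\nu_\Lambda(T>(\alpha+1)r)\le C/b(r)$.
\end{lemma}

\begin{proof}
Call a site $x\in\cW$ {\it bad} if $\ell(x)<r$ and the length of its path differs from $\alpha\ell(x)$ by more than $r^{2/3}$. Use Wilson's algorithm, and translate the walk from $x$ to start at $o$. The expected number of bad sites is then at most
\begin{equation*}
\sum_{t\ge0}\P\Big(-\ell(Y_t)<r,\ \big||\LE(Y[0,t])|+\alpha\ell(Y_t)\big|>r^{2/3}\Big).
\end{equation*}
We bound the terms with $t\le C_2r$ by Lemma \ref{app:speed}, and the others by \eqref{eq:gauge}. The sum is at most $Ce^{-cr^{1/3}}$.

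By \eqref{eq:waves} and Lemmas \ref{lem:number} and \ref{lem:upper}, the following therefore hold outside an event of probability $C/b(r)$. There are at most $r^{1/4}$ waves, every site which topples has level less than $r$, and
\begin{equation*}
|n_k(x)-\alpha\ell(x)|\le r^{2/3}\qquad\text{for all }k\le N\text{ and }x\in W_k.
\end{equation*}

On this event, let $M=\lceil2r^{2/3}+\alpha L\rceil+1$. Schedule the toppling of $x$ in wave $k$ at time
\begin{equation*}
\sigma(x,k)=n_k(x)+kM .
\end{equation*}
If $j<k$, $y\in W_j$, $x\in W_k$ and $|x-y|\le L$, then $\sigma(y,j)<\sigma(x,k)$. So before time $\sigma(x,k)$, the site $x$ has toppled exactly in the earlier waves which contain it. It has received all its grains from the earlier waves, and also those sent in wave $k$ by sites with smaller $n_k$. Hence $x$ is unstable at that time. The schedule is thus legal, and it topples each site at most once per step.

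Let $u_t$ and $\tilde u_t$ count the topplings up to time $t$ in the parallel dynamics and in the schedule. We have $u_t\ge\tilde u_t$ by induction. Indeed, if $u_t\ge\tilde u_t$ and $u_t(x)=\tilde u_t(x)$, then $x$ holds at least as many grains in the parallel dynamics as in the schedule. Both procedures perform the same topplings in total. Therefore, for large $r$,
\begin{equation*}
T\le\max\sigma\le\alpha r+r^{2/3}+r^{1/4}M\le(\alpha+1)r.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponents}]
Each of the events $\{R\ge r\}$, $\{T\ge r\}$, $\{A\ge n\}$ and $\{S\ge n\}$ necessarily occurs if a site outside a sufficiently large fixed ball topples. Until such a toppling, the dynamics only involves sites within distance $L$ of that ball. These are therefore cylinder events, and by Theorem \ref{thm:measure} their $\nu$-probabilities are the limits of their $\nu_\Lambda$-probabilities. By monotonicity, it is enough to consider large $r$ and $n$.

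We begin with the upper bounds. By \eqref{eq:waves}, \eqref{eq:dhar} and \eqref{eq:gauge}, for a large constant $C_3$,
\begin{equation*}
\nu_\Lambda(R\ge C_3r)\le CQ(r)+\sum_{\ell(x)<r,\ |x|\ge C_3r}G(x)\le\frac C{b(r)}+Ce^{-r}.
\end{equation*}
The bound for $T$ is Lemma \ref{lem:duration}. Next, $A\le S$ and $\min(S,n)\le\sum_k\min(|W_k|,n)$. By \eqref{eq:waves}, \eqref{eq:onepoint} and \eqref{eq:slabs},
\begin{equation*}
\nu_\Lambda(S\ge n)\le\frac Cn\,\E\min(|\cW|,n)\le\frac Cn\Big(\sum_{\ell(x)<r}G(x)+nQ(r)\Big)\le C\Big(\frac rn+\frac1{b(r)}\Big).
\end{equation*}
Choosing $r$ with $rb(r)=n$ gives $\nu_\Lambda(S\ge n)\le C/b(r)$.

For the lower bounds, combine Lemma \ref{lem:lower} with \eqref{eq:last}. For large $\Lambda$, with probability at least $c/b(r)$, the last wave contains at least $crb(r)$ sites of level at least $r$. On this event, $R\ge r$, $T\ge r/L$ and $S\ge A\ge crb(r)$.

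It remains to solve $rb(r)\asymp n$. This gives $r\asymp n^{2/3}$ for $d=2$, $r\asymp(n\log n)^{1/2}$ for $d=3$, and $r\asymp n^{1/2}$ for $d\ge4$. The corresponding values of $1/b(r)$ are the ones in the statement.
\end{proof}

\subsection{Amoeba Interpretation}

The characteristic polynomial of the rule is $D-\sum_va(v)z^v$. The convex set
\begin{equation*}
\Big\{\mu\in\R^d:\ \sum_va(v)e^{\mu\cdot v}<D\Big\}
\end{equation*}
is a component of the complement of its amoeba. It plays the role of the gaseous region in \cite{Chh}. Conservation of sand places the origin on its boundary, and the drift $m$ is the outward normal there.

This explains how the two theorems fit together. The heights are governed by the loops of the walk. Loop weights do not depend on the gauge, so they can be computed at an interior point, where the walk is massive. An avalanche is made of open paths, whose weights do depend on the gauge, and it sees the boundary point. As $m\to0$, the region shrinks to a point. We leave open the behavior of the avalanches in the resulting scaling window, at distances of order $1/|m|$.

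\appendix
\section{}

We prove the two random walk estimates used in Section \ref{sec:avalanches}.

\begin{lemma}\label{app:cap}
For $n\ge3$, we have $\E\Cp(Y[0,n])\le Cb(n)$.
\end{lemma}

\begin{proof}
Write $K=Y[0,n]$. For $d\ge4$, use $\Cp(K)\le n+1$. In the other cases, we may assume that $n$ is large. We use the following consequence of \eqref{eq:lastexit}, valid for any points $y_1,\dots,y_q$:
\begin{equation}\label{eq:test}
\sum_{z\in K}\es_K(z)\sum_{i=1}^qG(y_i-z)\le q.
\end{equation}

Let $d=2$, and write $x^\perp$ for the component of $x$ orthogonal to $m$. The walk $Y^\perp$ has mean zero, so $w=\max_{i\le n}|Y_i^\perp|$ satisfies $\E w\le C\sqrt n$. Let
\begin{equation*}
B=\{y\in\Z^2:\ Ln<\ell(y)\le Ln+L,\ |y^\perp|\le w+C_4\sqrt n\}.
\end{equation*}
Start a forward walk at $z\in K$. By \eqref{eq:gauge}, it passes level $Ln$ within $Cn$ steps with probability at least $3/4$. If $C_4$ is large, Kolmogorov's inequality shows that its transverse displacement stays below $C_4\sqrt n$ during these steps with probability at least $3/4$. Hence $\sum_{y\in B}G(y-z)\ge1/2$. By \eqref{eq:test}, $\Cp(K)\le2|B|\le C(w+\sqrt n)$.

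Let $d=3$. Extend $Y$ to negative times with independent increments. For $0\le j\le n$, put $\Gamma_j=\sum_{i=1}^nG(Y_{j-i}-Y_j)$. This has the law of $\sum_{i=1}^nG(X_i)$. Define
\begin{equation*}
\chi_i=\Big(1-\frac{|X_i-mi|}{2L\sqrt i}\Big)_+ .
\end{equation*}
Since $\E|X_i-mi|\le L\sqrt i$, we have $\E\chi_i\ge1/2$. By Lemma \ref{lem:green}, $G(X_i)\ge c\chi_i/i$ for $i\ge n_0$.

For $i\le k$, replace $X_k-mk$ by $X_k-X_i-m(k-i)$ in the definition of $\chi_k$. The result is independent of $\chi_i$, and differs from $\chi_k$ by at most $|X_i-mi|/(2L\sqrt k)$. Hence $|\Cov(\chi_i,\chi_k)|\le\sqrt{i/k}$. The sum $\sum_{i=n_0}^n\chi_i/i$ thus has mean at least $c\log n$ and variance at most $C\log n$. By Chebyshev's inequality, there is $c_1>0$ with
\begin{equation*}
\P(\Gamma_j<c_1\log n)\le C/\log n .
\end{equation*}

Apply \eqref{eq:test} to the points $Y_{-n},\dots,Y_n$. The sites $Y_j$ with $\Gamma_j\ge c_1\log n$ contribute at most $(2n+1)/(c_1\log n)$ to $\Cp(K)$. Every other site contributes at most one, and their expected number is at most $Cn/\log n$.
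\end{proof}

\begin{lemma}\label{app:speed}
There is $\alpha>0$ with the following property. For each $C_2$, there are $c,C>0$ such that for all $r\ge1$ and $t\le C_2r$,
\begin{equation*}
\P\Big(\big||\LE(Y[0,t])|+\alpha\ell(Y_t)\big|>r^{2/3}\Big)\le Ce^{-cr^{1/3}}.
\end{equation*}
\end{lemma}

\begin{proof}
Call $s\ge1$ a {\it record} if $\ell(Y_s)<\ell(Y_{s'})$ for all $s'<s$. Call a record a {\it regeneration time} if also $\ell(Y_{s'})\le\ell(Y_s)$ for all $s'>s$. This is the usual renewal structure \cite{SZ}, and the pieces of the walk between consecutive regeneration times are i.i.d.

Their durations, and the first regeneration time, have exponential tails. Indeed, each record is a regeneration time with a fixed positive probability. If it is not one, wait until the walk rises above that level, and then until the next record. This takes more than $n$ steps only if the rise occurs after $\delta n$ steps, or if after $n$ steps the walk has descended by at most $L\delta n$. For small $\delta$, both events have exponentially small probability by \eqref{eq:gauge}. A regeneration time is thus found after a geometric number of attempts, each with an exponential tail.

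Different pieces occupy disjoint ranges of levels, apart from their endpoints. So $\LE(Y[0,t])$ is the concatenation of the loop erasures of the complete pieces and of the initial and final parts. Let $\alpha$ be the mean length of the loop erasure of a piece, divided by the mean drop in level across a piece. Then $|\LE(Y[0,t])|+\alpha\ell(Y_t)$ is a sum of at most $t$ centered i.i.d.\ variables with exponential tails, plus the contributions of the initial and final parts.

With probability at least $1-Cre^{-c\sqrt r}$, these two parts last at most $\sqrt r$ steps each. By Bernstein's inequality and a union bound over the number of terms, all the partial sums are at most $r^{2/3}/2$ in absolute value with probability at least $1-Cre^{-cr^{1/3}}$. Adjusting the constants completes the proof.
\end{proof}

\end{document}
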